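# Kirchhoff plate theory without interpenetration of matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Γ-limit of three-dimensional nonlinear elasticity in the bending regime when deformations are required to be injective. For every strictly star-shaped Lipschitz plate, in particular every convex one, the limit is the Kirchhoff energy restricted to those $W^{2,2}$ isometric immersions whose touching sheets can be consistently ordered. The self-contact set is arbitrary, and no contact energy appears. The limit is the same for almost everywhere injective maps, homeomorphisms and smooth embeddings. We also show that the same ordering condition characterizes the $C^1$ immersions that are limits of embeddings.

## 1. Introduction

Let $\omega\subset\mathbb R^2$ be a bounded Lipschitz domain and let $\Omega=\omega\times(-\frac12,\frac12)$, with points $(x,t)$. The rescaled energy of a plate of thickness $h$ is
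$$E_h(u)=\frac1{h^2}\int_\Omega W(\nabla_hu),\qquad \nabla_hu=(\partial_1u\,|\,\partial_2u\,|\,h^{-1}\partial_tu).$$
We assume that $W:\mathbb R^{3\times3}\to[0,\infty]$ is Borel, frame indifferent and $C^2$ near $SO(3)$, with $W(\mathrm{Id})=0$ and $W\ge c\operatorname{dist}^2(\cdot,SO(3))$ for some $c>0$. Put $Q_3(A)=D^2W(\mathrm{Id})(A,A)$. Let $Q_2(G)$ be the minimum of $Q_3$ over matrices with upper left $2\times2$ block $G$.

Friesecke, James and Müller [FJM] proved that $E_h$ Γ-converges to the Kirchhoff energy
$$I(y)=\frac1{24}\int_\omega Q_2(\mathrm{II}),\qquad y\in W^{2,2}_{\rm iso}(\omega)=\{y\in W^{2,2}(\omega;\mathbb R^3):\nabla y^T\nabla y=\mathrm{Id}\}.$$
Here $n$ is the unit normal of $y$ and $\mathrm{II}=\nabla y^T\nabla n$. Their theorem allows the plate to pass through itself. We find the limit when this is forbidden.

### Previous results

- Pantz [Pan] proposed the closure of embeddings as the admissible class for bodies with self-contact, without deriving it as a Γ-limit.
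- Hornung [H1] studied the invertibility of low-energy deformations of thin films away from a boundary layer.
- Olbermann and Runa [OR] proved a necessary condition that applies in the bending regime: in a limit of a.e. injective deformations, no two sheets interpenetrate in a degree-theoretic sense. They do not characterize the limits or their energy.
- Bresciani [B] and Bresciani and Kružík [BK] obtained Γ-limits under injectivity in the linearized von Kármán regime, where the plate is nearly rigid.
- Davoli, Kružík, Piovano and Stefanelli [DKPS] treated second-gradient magnetoelastic membranes. Their full Γ-convergence theorem has a hypothesis that excludes self-contact.
- Benešová, Campbell, Hencl and Kružík [BCHK] found the Γ-limit under injectivity for rods in the plane, in the membrane scaling. They describe global injectivity in dimension reduction as largely open. They ask whether the uniform, weak and strong closures of injective maps $\mathbb R^2\to\mathbb R^3$ agree, and they ask for an explicit criterion for non-interpenetration.

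To my knowledge, no Γ-limit from three to two dimensions under injectivity was known in a setting that allows self-contact.

### New results

For a $C^1$ immersion $y:U\to\mathbb R^3$ of an open set $U\subset\mathbb R^2$, the set of *contact pairs* is
$$D=\{(a,b)\in U\times U:\ a\ne b,\ y(a)=y(b)\}.$$

**Definition.** The immersion $y$ is *stackable* if there is a continuous map $\nu:D\to S^2$ with the following properties.

- **(S1)** $\nu(a,b)$ is normal to $y$ at $a$ and at $b$. Write the sheets through $a$ and $b$ as graphs of $f_a,f_b$ over the common tangent plane, with height measured along $\nu(a,b)$. Then $f_a\le f_b$ near the contact point.
- **(S2)** $\nu(b,a)=-\nu(a,b)$.
- **(S3)** If $a,b,c$ are distinct points with the same image and $\nu(a,b)=\nu(b,c)$, then $\nu(a,c)=\nu(a,b)$.

Thus $\nu(a,b)$ tells on which side of the sheet through $a$ the sheet through $b$ lies. Layer orderings of this kind are used to define folded states in mathematical origami [DO, Ch. 11]. Here they are derived from elasticity.

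Let $\mathrm{Inj}$ be the set of $u\in W^{1,2}(\Omega;\mathbb R^3)$ that are injective outside a null set. Let $\mathrm{Emb}$ be the set of smooth orientation-preserving embeddings of $\overline\Omega$. Call $\omega$ *strictly star-shaped* if, after a translation, $\lambda\overline\omega\subset\omega$ for all $0\le\lambda<1$.

**Theorem A.**

1. *Let $h_k\to0$, $u_k\in\mathrm{Inj}$ and $\sup_kE_{h_k}(u_k)<\infty$. After subtracting constants and passing to a subsequence, $u_k\to y$ in $W^{1,2}(\Omega)$, where $y\in W^{2,2}_{\rm iso}(\omega)$ is stackable and $I(y)\le\liminf E_{h_k}(u_k)$.*
2. *Let $y\in W^{2,2}_{\rm iso}(\omega)$ be stackable. Suppose either that $\omega$ is strictly star-shaped, or that $\omega$ is simply connected and $y$ extends to a stackable $W^{2,2}$ isometric immersion near $\overline\omega$. Then there are $u_h\in\mathrm{Emb}$ with $u_h\to y$ in $W^{1,2}(\Omega)$ and $E_h(u_h)\to I(y)$.*

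*In particular, let $\omega$ be strictly star-shaped and $\mathrm{Emb}\subset\mathcal A_h\subset\mathrm{Inj}$. Set $E_h=+\infty$ outside $\mathcal A_h$. Then the Γ-limit of $E_h$ in $W^{1,2}(\Omega;\mathbb R^3)$ equals $I$ on stackable maps in $W^{2,2}_{\rm iso}(\omega)$, and $+\infty$ elsewhere.*

The class $\mathcal A_h$ may, for example, consist of Sobolev homeomorphisms, or of orientation-preserving maps satisfying the Ciarlet–Nečas condition.

**Theorem B.** *For a $C^1$ immersion $y:U\to\mathbb R^3$ the following are equivalent.*

1. *On every compact subset of $U$, $y$ is a uniform limit of continuous injective maps.*
2. *$y$ is stackable.*
3. *On every compact subset of $U$, $y$ is a $C^1$ limit of smooth embeddings.*

*Suppose also that $U=\omega$ is strictly star-shaped and $y\in W^{1,p}(\omega)$, with $2<p<\infty$. Then $y$ is stackable if and only if it is a limit of embeddings of $\overline\omega$ in any one of the uniform, weak $W^{1,p}$ and strong $W^{1,p}$ senses.*

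For thin films that are $C^1$ immersions, this answers both questions of [BCHK].

### The method

The starting point is the *approximate injectivity* of [DKPS]. There the ansatz $y+ht\,b$ is made injective by adding a corrector $f_h(x)$ independent of $t$. The existence of such a corrector, of size $o(h^2)$, is an assumption on $y$.

We construct a corrector from the stacking order. To separate layers of thickness $h$ we take $f_h=hV$. This stretches the plate by order $h$, which costs as much as bending, so one might expect an additional term in the limit. We show that the layers can slide so as to make this cost arbitrarily small.

For example, the roll $y=(\cos x_1,\sin x_1,x_2)$ is separated without stretching by $V=x_1n-\frac12x_1^2\,\partial_1y$. For general $y$ we obtain $V$ from a partition of unity on the Gauss sphere.

## 2. Results used

**(T1)** [FJM, Thm 3.1] Let $B\subset\mathbb R^3$ be the unit ball. For $w\in W^{1,2}(B;\mathbb R^3)$ there is $R\in SO(3)$ with $\|\nabla w-R\|_{L^2}\le C\|\operatorname{dist}(\nabla w,SO(3))\|_{L^2}$.

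**(T2)** [FJM, Thms 4.1 and 6.1] Theorem A(1) holds for arbitrary $u_k\in W^{1,2}$ if the word "stackable" is omitted. For discontinuous or infinite-valued $W$, apply this to a continuous minorant that satisfies our hypotheses and equals $W$ near $SO(3)$.

**(T3)** [Pak, MP, H2] Let $U$ be a bounded Lipschitz domain and $y\in W^{2,2}_{\rm iso}(U)$. Then $y\in C^1(U)$, and almost everywhere
$$\partial_i\partial_jy=-\mathrm{II}_{ij}\,n,\qquad \operatorname{rank}\nabla n\le1.$$
Call a point *flat* if $\nabla y$ is constant near it. Every non-flat point lies on a *ruling*, that is, an open segment in $U$ with endpoints on $\partial U$ on which $\nabla y$ is constant.

We also use the area formula for Sobolev maps, which holds after removing a null set from the domain [Haj]. Finally, the gradient of a scalar Sobolev function vanishes a.e. on the preimage of a null subset of $\mathbb R$.

## 3. Limits of injective maps are stackable

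**Proposition 1.** *Let $y:U\to\mathbb R^3$ be a $C^1$ immersion and let $Z\subset U$ be finite. Let $y_k$ be continuous maps, defined on any given compact subset of $U$ for large $k$, with $y_k\to y$ locally uniformly. Suppose that for any disjoint compact sets $A,A'\subset U\setminus Z$,*
$$y_k(A)\cap y_k(A')=\emptyset\quad\text{for large }k.\tag{1}$$
*Then $y$ is stackable.*

*Proof.* Fix a free ultrafilter on $\mathbb N$. "For most $k$" means for all $k$ in some set of this ultrafilter.

*Step 1: boxes and probes.* Let $(a_1,a_2)\in D$, and let $e$ be a unit vector tangent to neither sheet. Choose coordinates with $y(a_1)=0$ and $e=e_3$. For small $r$ there are disjoint compact neighbourhoods $A_i$ of $a_i$ that $y$ maps homeomorphically onto the graphs of $C^1$ functions $f_i$ over $S_r=[-r,r]^2$. Fix $M>\max_i\sup|f_i|$. We call these data a *box*. Below, $\{i,j\}=\{1,2\}$.

A *probe* is an upward oriented line $L$ that avoids $y(Z)$, meets each graph exactly once, and lies over the interior of $S_{r/2}$ between heights $-M$ and $M$. Let $\xi_i(L)\in A_i$ be the point that $y$ maps into $L$. A line avoiding $y(Z)$ is a probe if it is vertical and passes through the interior of $S_{r/2}$. It is also a probe if it is close enough to the vertical axis in position and direction.

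We need two facts.

**(a)** *For large $k$, every path in $S_{3r/4}\times\mathbb R$ from height $-M$ to height $M$ meets $y_k(A_i)$.*

Parametrize $y_k(A_i)$ by $g_k:S_r\to\mathbb R^3$, so that $g_k(p)\to(p,f_i(p))$ uniformly. For such a path $\gamma$, consider $g_k(p)-\gamma(s)$ on $S_r\times[0,1]$. Each of its three components has opposite signs on the corresponding pair of opposite faces. By the Poincaré–Miranda theorem it has a zero.

**(b)** *If $P\subset A_i$ is compact and $y(P)\cap y(Z)=\emptyset$, then $y_k(P)\cap y_k(A_j)=\emptyset$ for large $k$.*

For small $\delta$, the compact set $\{x\in A_j:\operatorname{dist}(y(x),y(P))\le\delta\}$ avoids $Z$, so (1) applies to it and $P$. Uniform convergence handles the rest of $A_j$.

*Step 2: the lower sheet.* Fix a probe $L$ and put $T_i^k=L\cap y_k(A_i)$. For large $k$ these compact sets are nonempty by (a). The points of $A_i$ that $y_k$ maps into $L$ converge to $\xi_i(L)$. Hence $T_1^k$ and $T_2^k$ are disjoint for large $k$, by (b). Let $\mathrm{first}_k(L)$ and $\mathrm{last}_k(L)$ be the indices of the sets containing the lowest and the highest point of $T_1^k\cup T_2^k$.

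We claim that for any probes $L,L'$,
$$\mathrm{first}_k(L)\ne\mathrm{last}_k(L')\quad\text{for large }k.\tag{2}$$
Suppose both equal $i$ for infinitely many $k$. Choose a compact path-connected set $P\subset A_i$ containing neighbourhoods of $\xi_i(L)$ and $\xi_i(L')$, such that $y(P)$ lies over $S_{r/2}$ and avoids $y(Z)$. This is possible because an open square minus finitely many points is connected.

Go up $L$ from height $-M$ to the lowest point of $T_i^k$. Continue inside $y_k(P)$ to the highest point of $L'\cap y_k(A_i)$. Then go up $L'$ to height $M$. By (b), this path avoids $y_k(A_j)$ when $k$ is large. That contradicts (a) and proves (2).

By (2) there is one index $i$, the *lower sheet* of the box, such that every probe has $\mathrm{first}_k(L)=i$ and $\mathrm{last}_k(L)=j$ for most $k$. Vertical probes give $f_i\le f_j$ on a dense subset of $S_{r/2}$, hence on all of it. Since $f_1(0)=f_2(0)$, the two sheets are tangent.

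Now take $e$ normal to the sheets. If $i$ is the lower sheet, define
$$\nu(a_i,a_j)=e,\qquad \nu(a_j,a_i)=-e.$$

*Step 3: consistency.* For large $k$, the set $T_i^k$ depends only on $y_k$ near $\xi_i(L)$. So two boxes have the same lower sheet whenever they share a probe with the same points $\xi_1,\xi_2$. Replacing $e$ by $-e$ exchanges "first" and "last", and leaves $\nu$ unchanged. Thus $\nu$ is well defined, and it satisfies (S1) and (S2).

Let $(a_1',a_2')\in D$ be close to $(a_1,a_2)$, with normal $e'$ close to $e$. Take a line of direction $e'$ that avoids $y(Z)$ and passes sufficiently near $y(a_1')$. It is a probe for the boxes at both pairs, with the same $\xi_1,\xi_2$. So the lower sheets agree, and $\nu$ is continuous.

Finally, let $a_1,a_2,a_3$ have the same image, with normal $e$. Use one probe for all three pairs. Then $\nu(a_l,a_m)=e$ exactly when the lowest point of $T_l^k$ lies below that of $T_m^k$ for most $k$. This relation is transitive, which gives (S3). ∎

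**Proposition 2.** *Let $h_k\to0$, $u_k\in\mathrm{Inj}$, $\sup_kE_{h_k}(u_k)<\infty$, and $u_k\to y\in W^{2,2}_{\rm iso}(\omega)$ in $L^2(\Omega)$. Then $y$ is stackable.*

*Proof.* As in [OR], we combine geometric rigidity with a.e. injectivity. Put $v_k(x,x_3)=u_k(x,x_3/h_k)$ on $\omega\times(-h_k/2,h_k/2)$. The measures
$$\mu_k=h_k^{-3}\operatorname{dist}^2(\nabla v_k,SO(3))\,dx\,dx_3$$
have bounded mass. Along a subsequence they converge weakly to a finite measure $\mu$. For a small universal $\eta>0$, fixed below, let
$$Z=\{x\in\omega:\mu(\{(x,0)\})\ge\eta\}.$$
This set is finite.

Let $B_k(x)$ be the ball of radius $h_k/2$ about $(x,0)$. For $\operatorname{dist}(x,\partial\omega)>h_k$, let $y_k(x)$ be the mean of $v_k$ over $B_k(x)$. The mass bound shows that the mean of $|\nabla v_k|^2$ over $B_k(x)$ is bounded uniformly in $k$ and $x$. So the $y_k$ are locally equi-Lipschitz. Jensen's inequality and Fubini's theorem give $y_k\to y$ in $L^2_{\rm loc}$. Hence the convergence is locally uniform.

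Suppose (1) fails. Along a subsequence there are then $a_k\to a$ and $b_k\to b$, with $a\ne b$ in $\omega\setminus Z$, such that $y_k(a_k)=y_k(b_k)=:p_k$. For large $k$ the balls $B_k(a_k)$ and $B_k(b_k)$ are disjoint, and each has $\mu_k$-measure less than $\eta$. On the unit ball $B$ define
$$w(z)=\frac2{h_k}\Big(v_k\big((a_k,0)+\tfrac{h_k}2z\big)-p_k\Big),$$
and define $\tilde w$ in the same way with $b_k$.

The map $w$ has mean zero and $\int_B\operatorname{dist}^2(\nabla w,SO(3))<8\eta$. By (T1) and Poincaré's inequality, $\|w-Rz\|^2_{W^{1,2}(B)}\le C\eta$ for some rotation $R$. By Chebyshev's inequality we can therefore fix $\eta$ so small that
$$\int_{\{|w|\le1.1\}}|\det\nabla w|\ge0.9\,|B|.$$
The same holds for $\tilde w$. After removing null sets, $w$ and $\tilde w$ are injective and have disjoint images. The area formula gives $1.8\,|B|\le1.1^3\,|B|$, which is false.

So (1) holds, and Proposition 1 applies. ∎

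## 4. Separating the layers

Let $y:U\to\mathbb R^3$ be a stackable $C^1$ immersion and let $K\subset U$ be compact. Since $y$ is locally injective, $D_K=D\cap(K\times K)$ is compact.

Call a continuous vector field $V$ *separating* if
$$(V(b)-V(a))\cdot\nu(a,b)>1\qquad\text{on }D_K.\tag{3}$$
This condition is open under uniform convergence on $K$. By (S1) it depends only on the normal component of $V$. For a continuous scalar function $\varphi$ put
$$[\varphi](a,b)=\big(\varphi(b)n(b)-\varphi(a)n(a)\big)\cdot\nu(a,b).$$
We use two gluing rules.

- **(G1)** Let $\pi$ be a continuous map from $K$ to a metric space, with $\pi(a)=\pi(b)$ on $D_K$. If $[\varphi]>1$ on all pairs of $D_K$ in one fibre of $\pi$, then the same holds in all nearby fibres. This is because $\{[\varphi]\le1\}\cap D_K$ is compact.
- **(G2)** If $\theta(a)=\theta(b)$, then $[\theta\varphi](a,b)=\theta(a)\,[\varphi](a,b)$.

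**Lemma 3.** *There is $\varphi_*\in C^1(U)$ with $[\varphi_*]>1$ on $D_K$. In particular, smooth separating fields exist.*

*Proof.* For $p\in y(K)$, the set $K\cap y^{-1}(p)$ is finite. Let $e$ be a common unit normal at its points. By (S2) and (S3) we can list these points as $a_1,\dots,a_m$, with $\nu(a_i,a_j)=e$ for $i<j$. Choose a smooth $\varphi_p$ with $\varphi_p(a_i)n(a_i)=2i\,e$. Then $[\varphi_p]\ge2$ on this fibre.

By (G1) with $\pi=y$, we have $[\varphi_p]>1$ on the fibres over a neighbourhood of $p$. Take a finite smooth partition of unity $\chi_j$ on $y(K)$ subordinate to these neighbourhoods. By (G2), $\varphi_*=\sum_j\chi_j(y)\varphi_{p_j}$ has the required property. Any smooth field uniformly close to $\varphi_*n$ on $K$ is separating. ∎

Let $\rho\ge0$ be an even mollifier supported in the unit disc. Put $y_h=y*\rho_h$ and $n_h=n*\rho_h$, where $\rho_h=h^{-2}\rho(\cdot/h)$. For smooth fields $V,c,d$ defined near $K$, set
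$$u_h(x,t)=y_h+hV+ht\,n_h+h^2\Big(t\,c+\frac{t^2}2\,d\Big).\tag{4}$$
Write $R=(\nabla y\,|\,n)$.

**Lemma 4.** *$\nabla_hu_h\to R$ uniformly for $x$ near $K$ and $|t|\le\frac12$. If $V$ is separating, then $u_h$ is injective on $K\times[-\frac12,\frac12]$ for small $h$.*

*Proof.* Since $y$ is $C^1$ and $\rho$ is even, $y_h-y=o(h)$ locally uniformly. Since $n$ is continuous, $h\nabla n_h\to0$ locally uniformly. This gives the first claim, and also the uniform expansion
$$u_h=y+h(V+tn)+o(h).\tag{5}$$

Suppose $u_h(a_h,s_h)=u_h(b_h,t_h)$ for distinct points, along a sequence $h\to0$. We may assume $(a_h,s_h)\to(a,s)$ and $(b_h,t_h)\to(b,t)$. Then $y(a)=y(b)$.

If $a=b$, integrate along the segment between the two points. This gives
$$0=(R(a)+o(1))\,\big(b_h-a_h,\ h(t_h-s_h)\big)^T,$$
which is impossible because $R(a)$ is invertible.

If $a\ne b$, then $(a,b)\in D_K$. Take coordinates with $y(a)=0$ and $\nu(a,b)=e_3$, and put $F(p,z)=z-f_a(p)$. This function is $C^1$ near $0$, and $\nabla F(0)=e_3$. By (S1), $F(y(a_h))=0\le F(y(b_h))$. Hence (5) gives
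$$0=F(u_h(b_h,t_h))-F(u_h(a_h,s_h))\ge h\big((V(b)-V(a))\cdot\nu(a,b)-1\big)+o(h).$$
This contradicts (3). ∎

**Lemma 5.** *Suppose also that $y\in W^{2,2}_{\rm iso}(U)$ and $K=\overline\omega$. For every smooth $V$ and every $\varepsilon>0$, there are smooth $c,d$ such that the maps (4) satisfy*
$$\lim_{h\to0}E_h(u_h)\le I(y)+\frac12\int_\omega Q_2(\nabla y^T\nabla V)+\varepsilon.$$

*Proof.* We use a commutator estimate of the type in [CDS]. Let $R_h=R*\rho_h$. Since $R^TR=\mathrm{Id}$,
$$\mathrm{Id}-R_h^TR_h(x)=\int\rho_h(z)\,\big(R(x-z)-R_h(x)\big)^T\big(R(x-z)-R_h(x)\big)\,dz.$$
Let $m_h$ be the largest oscillation of $R$ on discs of radius $h$ centred in $\overline\omega$. Then $m_h\to0$, and
$$|\mathrm{Id}-R_h^TR_h|(x)\le m_h\Big(\int\rho_h(z)\,|R(x-z)-R(x)|^2dz\Big)^{1/2}.$$
Therefore $\|\mathrm{Id}-R_h^TR_h\|_{L^2(\omega)}\le m_h\,h\,\|\nabla R\|_{L^2(U)}=o(h)$.

Write $\nabla_hu_h=R_h+hA_h$. Then $hA_h\to0$ uniformly, and
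$$A_h\to A=(\nabla V+t\nabla n\,|\,c+td)\quad\text{in }L^2(\Omega).$$
It follows that
$$G_h:=\frac{\nabla_hu_h^T\nabla_hu_h-\mathrm{Id}}{2h}=\frac{R_h^TR_h-\mathrm{Id}}{2h}+\operatorname{sym}(R_h^TA_h)+\frac h2A_h^TA_h$$
converges in $L^2$ to $\operatorname{sym}(R^TA)$. Also $hG_h\to0$ uniformly.

For small $h$, frame indifference gives $W(\nabla_hu_h)=W(\sqrt{\mathrm{Id}+2hG_h})$. The form $Q_3$ depends only on the symmetric part of its argument. Taylor expansion and integration in $t$ now give
$$E_h(u_h)\to\frac12\int_\omega Q_3\big(R^T(\nabla V\,|\,c)\big)+\frac1{24}\int_\omega Q_3\big(R^T(\nabla n\,|\,d)\big).$$
The pointwise minima of the two integrands over $c$ and $d$ are $Q_2(\nabla y^T\nabla V)$ and $Q_2(\mathrm{II})$. Since $Q_3$ is positive definite on symmetric matrices, the minimizers lie in $L^2(\omega)$. Approximate them in $L^2$ by smooth fields. ∎

## 5. Separation costs no energy

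In this section $U$ is a bounded Lipschitz domain and $y\in W^{2,2}_{\rm iso}(U)$ is stackable. For $e\in S^2$ let
$$C_e=\{x\in U:n(x)=\pm e\}.$$
This is the critical set of the height function $H=y\cdot e$. We first show that for most $e$ it consists of strict ridges and valleys.

**Lemma 6.** *There is a Borel set $\Sigma=-\Sigma\subset S^2$ with $\mathcal H^1(\Sigma)=0$ such that the following holds for $e\notin\Sigma$.*

*The set $C_e$ is a union of pairwise disjoint rulings, each relatively open in $C_e$. Each such ruling $\ell$ has a sign $\sigma(\ell)=\pm1$ such that*
$$\sigma(\ell)\,(H-H|_\ell)>0$$
*off $\ell$, in a neighbourhood of each point of $\ell$.*

*Proof.* Choose countable dense families of horizontal and of vertical lines on which $n$ is locally absolutely continuous in $U$. Let $X$ consist of

- the flat points, and
- the points of these lines where the derivative of $n$ along the line vanishes or does not exist.

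On the flat points, $n$ takes countably many values. On each line, the image of the listed points has length zero, by absolute continuity. So $\mathcal H^1(n(X))=0$. Let $\Sigma$ be a symmetric Borel $\mathcal H^1$-null set containing $n(X)$.

Let $e\notin\Sigma$. No point of $C_e$ is flat, so $C_e$ is a union of rulings by (T3). Fix one of them, $\ell$. One of the chosen lines crosses $\ell$ transversally. Take Euclidean coordinates $(z_1,z_2)$ in which $\ell\subset\{z_2=0\}$, the crossing point is $0$, and the line is $\tau(s)=(\kappa s,s)$.

We have $\nabla H=\nabla y^Te=\pm\nabla y^T(n(0)-n)$. The derivative $(n\circ\tau)'(0)$ exists, is nonzero, and is orthogonal to $n(0)$. Hence
$$\nabla H(\tau(s))=s\beta+o(s)\quad\text{for some }\beta=(\beta_1,\beta_2)\ne0.\tag{6}$$

*Step 1: nearby rulings.* Let $J$ be a compact interval with $J\times\{0\}\subset\ell$ and with $0$ in its interior. Some rectangle $J\times[-\delta,\delta]$ lies in $U$. Let $m$ be a ruling disjoint from $\ell$ that passes through a point $z$. Assume that $z_2$ is small and that $z_1$ lies in a fixed compact subset of the interior of $J$.

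By convexity of the rectangle, the line containing $m$ misses $J\times\{0\}$. So this line is the graph of an affine function $g$ of constant sign on $J$. This forces $\max_J|g|\le C|z_2|$. Thus $m$ contains the graph of $g$ over $J$, and
$$m\text{ contains a point }\tau(s)\text{ with }|s|\le C|z_2|\text{ and }\operatorname{sign}s=\operatorname{sign}z_2.\tag{7}$$

*Step 2: no other ruling meets $\ell$, and $\beta_2\ne0$.* There are non-flat points $\tau(s_k)$ with $s_k\downarrow0$. Otherwise $\nabla H\circ\tau$ would be constant on some interval $(0,s_0)$, contrary to (6). Let $m_k$ be rulings through these points. For large $k$ they are disjoint from $C_e$, by (6). By Step 1, over every $J$ they are graphs of size $O(s_k)$.

Any other ruling that met $\ell$ would lie in $C_e$ and cross $\ell$ transversally. It would then meet $m_k$ for large $k$, which is impossible.

The increment of $H$ along $m_k$ over $J$ equals $s_k\beta_1|J|+o(s_k)$, by (6). This increment is also $o(s_k)$, because $H$ is $C^1$ and $\nabla H=0$ on $\ell$. So $\beta_1=0$, and therefore $\beta_2\ne0$.

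*Step 3: the sign.* Let $z$ be close to a given point of $\ell$, with $z_2\ne0$. If $z$ is not flat, put $z'=z$. If $z$ is flat, move vertically towards $\ell$ until the first non-flat point $z'$. In the second case $\nabla y(z')=\nabla y(z)$ and $z\notin C_e$, so $z'\notin\ell$.

In both cases a ruling through $z'$ is disjoint from $\ell$, by Step 2. By (7), $\nabla H(z)=\nabla H(\tau(s))$ for a small $s$ with the sign of $z_2$. By (6), $\partial_2H(z)$ has the sign of $\beta_2z_2$. Thus $z\notin C_e$. Integration in $z_2$ proves the lemma with $\sigma(\ell)=\operatorname{sign}\beta_2$. ∎

Fix $e\notin\Sigma$. For rulings $\ell,\ell'\subset C_e$, write $\ell\prec\ell'$ if there is $(a,b)\in D$ with $a\in\ell$, $b\in\ell'$ and $\nu(a,b)=e$.

**Lemma 7.** *The relation $\prec$ has no cycles.*

*Proof.* The map $y$ sends each ruling isometrically onto an open straight segment. Let $\ell\prec\ell'$ through the pair $(a,b)$, and take the graphs $f_a\le f_b$ from (S1). Near the contact point, $f_a$ vanishes exactly on $y(\ell)$ and has sign $\sigma(\ell)$ elsewhere. The same holds for $f_b$ and $\ell'$.

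Hence $\sigma(\ell)\le\sigma(\ell')$. If the signs are equal, one zero set contains the other, so $y(\ell)$ and $y(\ell')$ are collinear.

Take a shortest cycle $\ell_1\prec\dots\prec\ell_m\prec\ell_1$. All its signs are equal. So all the images $J_i=y(\ell_i)$ are open intervals of one line. For two distinct rulings, the contact pairs over $J_i\cap J_j$ form a connected set, on which $\nu=\pm e$ is constant.

We have $m\ne1$, because $y$ is injective on a ruling. We have $m\neq2$, by this constancy and (S2).

Let $m\ge3$, with indices taken modulo $m$. Choose $i$ so that $J_i$ has the leftmost right endpoint. Both $J_{i-1}$ and $J_{i+1}$ meet $J_i$, so both contain the points of $J_i$ near its right end. At such a point, (S3) gives $\ell_{i-1}\prec\ell_{i+1}$. This shortens the cycle, a contradiction. ∎

**Proposition 8.** *Let $\omega$ be a simply connected Lipschitz domain with $K=\overline\omega\subset U$. For every $\varepsilon>0$ there is a smooth separating field $V$ with*
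$$\|\nabla y^T\nabla V\|_{L^2(\omega)}<\varepsilon.$$

*Proof.* *Step 1: one normal direction.* Let $e\notin\Sigma$. By Lemma 6, the compact set $C_e\cap K$ meets only finitely many rulings $\ell\subset C_e$. The sets $\ell\cap K$ are compact and disjoint. By Lemma 7 we can assign integers $r(\ell)$ to these rulings so that $\ell\prec\ell'$ implies $r(\ell)<r(\ell')$.

Choose $\varphi_e\in C^\infty(\mathbb R^2)$ equal to the constant $2r(\ell)\,(n|_\ell\cdot e)$ near each $\ell\cap K$. Then $\varphi_en=2r(\ell)e$ on $\ell\cap K$. So $[\varphi_e]\ge2$ on the pairs of $D_K$ that lie in $C_e$.

Apply (G1) to the map $\pi=\pm n$ with values in $\mathbb{RP}^2$. Together with compactness of $K$, this gives an open set $O_e=-O_e\subset S^2$ containing $e$ such that
$$[\varphi_e](a,b)>1\ \text{ if }(a,b)\in D_K\text{ and }n(a)\in O_e,\qquad \nabla\varphi_e=0\ \text{ on }K\cap n^{-1}(O_e).\tag{8}$$

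*Step 2: gluing on the sphere.* Each coordinate projection of $\Sigma$ is Lebesgue null. Hence $\nabla n=0$ a.e. on $n^{-1}(\Sigma)$. The sets $O_e$ therefore cover a set of full measure for the image of $|\mathrm{II}|^2dx$ under $n$. Given $\delta>0$, choose a symmetric compact set $T\subset\bigcup_eO_e$ with
$$\int_{\omega\setminus n^{-1}(T)}|\mathrm{II}|^2<\delta^2.$$

Choose smooth even functions $\chi_1,\dots,\chi_N\ge0$ on $S^2$, with $\operatorname{supp}\chi_j\subset O_{e_j}$, whose sum is at most $1$ and equals $1$ on $T$. Put $\chi_0=1-\sum_{j\ge1}\chi_j$. With $\varphi_*$ from Lemma 3, define
$$\psi=\sum_{j=1}^N\chi_j(n)\,\varphi_{e_j},\qquad \varphi=\psi+\chi_0(n)\,\varphi_*.$$
These functions are continuous and locally $W^{1,2}$ in $U$. On $D$ we have $n(a)=\pm n(b)$. So (G2) and (8) give $[\varphi]>1$ on $D_K$. Moreover,
$$\|(\varphi-\psi)\,\mathrm{II}\|_{L^2(\omega)}\le\delta\max_K|\varphi_*|.\tag{9}$$

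*Step 3: $\psi\,\mathrm{II}$ is a gradient.* For $f,g\in W^{1,2}$ we have, in distributions,
$$\operatorname{curl}(f\nabla g)=\nabla f\wedge\nabla g:=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g.$$
The $i$-th row of $\psi\,\mathrm{II}$ is $\sum_k(\psi\,\partial_iy^k)\nabla n^k$, where superscripts denote components. Its curl in $\omega$ is
$$\sum_k\partial_iy^k\ \nabla\psi\wedge\nabla n^k+\psi\,\big(\partial_1\partial_iy\cdot\partial_2n-\partial_2\partial_iy\cdot\partial_1n\big).$$

By (8), $\nabla\psi=\sum_j\varphi_{e_j}\nabla(\chi_j\circ n)$ in $\omega$. This is pointwise a linear combination of the vectors $\nabla n^l$. Since $\operatorname{rank}\nabla n\le1$, the first sum vanishes. The second term vanishes because $\partial_j\partial_iy$ is parallel to $n$, while the derivatives of $n$ are orthogonal to $n$.

Since $\omega$ is a simply connected Lipschitz domain, $\psi\,\mathrm{II}=\nabla w$ for some $w\in W^{1,2}(\omega;\mathbb R^2)$.

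*Step 4: sliding.* Choose $\tilde w\in C^\infty(\mathbb R^2;\mathbb R^2)$ with $\|\nabla\tilde w-\nabla w\|_{L^2(\omega)}<\delta$. Set
$$V_0=\varphi\,n-(\nabla y)\,\tilde w.$$
This field is continuous and locally $W^{1,2}$ in $U$. It is separating, because its normal component is $\varphi$. By (T3),
$$\nabla y^T\nabla V_0=\varphi\,\mathrm{II}-\nabla\tilde w.$$
By (9), the $L^2(\omega)$ norm of this matrix is at most $\delta(1+\max_K|\varphi_*|)$. Since $\varphi_*$ does not depend on $\delta$, we can make this less than $\varepsilon$.

Mollifications of $V_0$ converge uniformly on $K$ and in $W^{1,2}(\omega)$. A sufficiently fine one is the required $V$. ∎

## 6. Proofs of the theorems

**Proof of Theorem A.** Part (1) follows from (T2) and Proposition 2.

For part (2), let $I^+$ be the Γ-upper limit in $W^{1,2}(\Omega)$ of $E_h$ restricted to $\mathrm{Emb}$. This functional is lower semicontinuous, and its value at each point is attained by a recovery family. By (T2) it suffices to prove $I^+(y)\le I(y)$.

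Suppose first that $\omega$ is simply connected and that $y$ extends stackably to a neighbourhood $U$ of $\overline\omega$. We may take $U$ to be a bounded Lipschitz domain. Take $V$ from Proposition 8 and $c,d$ from Lemma 5. By Lemma 4, the maps (4) belong to $\mathrm{Emb}$ for small $h$ and converge to $y$ in $W^{1,2}$. Thus
$$I^+(y)\le I(y)+C\varepsilon^2+\varepsilon.$$
Let $\varepsilon\to0$.

Now let $\omega$ be strictly star-shaped, so in particular simply connected. For $0<\lambda<1$, the map $y^\lambda(x)=\lambda^{-1}y(\lambda x)$ is a stackable $W^{2,2}$ isometric immersion of $\lambda^{-1}\omega\supset\overline\omega$. By the first case,
$$I^+(y^\lambda)\le I(y^\lambda)=\frac1{24}\int_{\lambda\omega}Q_2(\mathrm{II})\le I(y).$$
As $\lambda\uparrow1$, $y^\lambda\to y$ in $W^{1,2}(\omega)$. Lower semicontinuity gives $I^+(y)\le I(y)$. ∎

**Proof of Theorem B.** Statement 1 implies statement 2 by Proposition 1, with $Z=\emptyset$ and a compact exhaustion of $U$.

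Assume statement 2 and fix a compact set $K$. By Lemmas 3 and 4, the maps $u_h(\cdot,0)=y_h+hV$ are smooth embeddings of $K$ for small $h$, and they converge to $y$ in $C^1$. This is statement 3, which implies statement 1.

For the last assertion, strong $W^{1,p}$ convergence implies weak convergence, which implies uniform convergence because $p>2$. If $y$ is a uniform limit of embeddings, it is stackable by the first part.

Conversely, let $y$ be stackable and take $K=\lambda\overline\omega$. For small $h$ the maps $(y_h+hV)(\lambda\,\cdot)$ are smooth embeddings of $\overline\omega$. They converge to $y(\lambda\,\cdot)$ in $W^{1,p}(\omega)$. Since $y(\lambda\,\cdot)\to y$ in $W^{1,p}(\omega)$ as $\lambda\uparrow1$, a diagonal sequence converges strongly to $y$. ∎

**Corollary.** *Let $\omega$ be strictly star-shaped, $g\in L^2(\omega;\mathbb R^3)$ and $\mathrm{Emb}\subset\mathcal A_h\subset\mathrm{Inj}$. Then $I(y)-\int_\omega g\cdot y$ attains its minimum over stackable $y\in W^{2,2}_{\rm iso}(\omega)$ of mean zero. This minimum is the limit of the infima of $E_h(u)-\int_\Omega g\cdot u$ over $u\in\mathcal A_h$ of mean zero. Almost minimizers converge, along subsequences, to minimizers.*

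*Proof.* For $u$ of mean zero and $h\le1$ we have $\|u\|_{W^{1,2}}\le C(1+hE_h(u)^{1/2})$. Comparison with the flat plate shows that almost minimizers have bounded $E_h$. The load term is continuous, and translations of embeddings are embeddings. The claims now follow from Theorem A. ∎

**Scope.** The lower bound holds on every bounded Lipschitz domain. The upper bound uses simple connectivity in Step 3 of Proposition 8, and uses star-shapedness to handle contact at the edge of the plate. I do not prove it for arbitrary domains or under prescribed boundary values. The closure question of [BCHK] for maps that are not $C^1$ immersions is also not addressed here.
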